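\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Hp}{\mathcal{H}_{\rm pot}}
\newcommand{\dy}{\,\mathrm{d}y}
\newcommand{\dv}{{\rm div}}

\begin{document}

\title[Liouville theorems under first moment conditions]{Liouville theorems for degenerate random conductances under first moment conditions}
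\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study harmonic functions on $\Z^d$ for stationary, ergodic conductances, assuming only that the conductances and their inverses are integrable. We prove that almost surely every harmonic function satisfying
\begin{equation*}
|u(x)|\leq C(1+|x|)^{\beta}
\end{equation*}
for some $\beta<2$ is a linear combination of a constant and the $d$ harmonic coordinates. This follows from a first-order Taylor estimate for functions that are harmonic in a large cube. We also show that the theory breaks down beyond quadratic growth: for $d\geq 3$ and every $\beta>2$ there are conductances with the same integrability for which the harmonic functions with the above growth form a space of infinite dimension.
\end{abstract}

\maketitle
{\small
\noindent\textbf{Keywords:} Stochastic homogenization, random conductance model, degenerate ellipticity, Liouville theorem, large-scale regularity

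\noindent\textbf{MSC 2020:} 35B53, 35B27, 60K37, 35J70
}

\section{Introduction}
Avellaneda and Lin \cite{AL87,AL89} discovered that a divergence-form equation with periodic, uniformly elliptic coefficients inherits on large scales the regularity of its homogenized limit. They deduced that it has exactly as many entire solutions of a given polynomial growth as the Laplace equation. We are concerned with the same question for the operator
\begin{equation}\label{eq:L}
Lu(x)=\sum_{y\sim x}a_{xy}\,(u(y)-u(x)),\qquad x\in\Z^d,
\end{equation}
where the conductances $a_{xy}=a_{yx}>0$ are stationary and ergodic (see \cite{Bi} for a survey of this model). Here the affine functions are replaced by $c+\xi\cdot\Phi$, where $\Phi(x)=x+\chi(x)$ are the harmonic coordinates and $\chi$ is the corrector. The classical argument runs as follows. A bounded solution of $Lu=0$ in a cube $Q_r$ of size $r\gg1$ is close in the mean to a solution of the homogenized equation. On a smaller cube $Q_{\theta r}$ it is therefore close in the mean to some $c+\xi\cdot\Phi$. An interior estimate for harmonic functions, such as
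\begin{equation}\label{eq:meanvalue}
\max_{Q_r}|v|\leq Cr^{-d}\sum_{Q_{2r}}|v|,
\end{equation}
makes this approximation uniform, so that the step can be repeated with $u-c-\xi\cdot\Phi$. The iteration yields a large-scale $C^{1,\alpha}$-estimate. This in turn gives the first-order Liouville theorem: harmonic functions of growth $O(|x|^\beta)$ with $\beta<2$ are of the form $c+\xi\cdot\Phi$.

In random media, Benjamini, Duminil-Copin, Kozma and Yadin \cite{BDKY} excluded non-constant sublinear harmonic functions in a wide class of stationary environments by an entropy method. On the supercritical percolation cluster they also identified those of linear growth. Large-scale regularity for uniformly elliptic random coefficients was initiated by Armstrong and Smart \cite{AS}, and Gloria, Neukamm and Otto \cite{GNO} proved the first-order Liouville theorem under ergodicity alone. Liouville theorems of every order can be found in \cite{FO,AKM} and, for percolation clusters, in \cite{AD}.

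For ergodic coefficients that are not uniformly elliptic one usually assumes that
\begin{equation}\label{eq:pq}
\E[|a|^p]+\E[|a^{-1}|^q]<+\infty.
\end{equation}
The earlier result closest to ours is due to Bella, Fehrman and Otto \cite{BFO}. They obtain the $C^{1,\alpha}$-estimate and the first-order Liouville theorem, for systems in the continuum, when $1/p+1/q\leq 2/d$. Interior estimates like \eqref{eq:meanvalue} were established on the lattice for $1/p+1/q<2/d$ in \cite{ADS}. Bella and Sch\"affner \cite{BS20,BS21} extended them to
\begin{equation}\label{eq:BS}
\frac1p+\frac1q<\frac{2}{d-1}
\end{equation}
and to $p=q=1$ in the plane. This is essentially the limit of such estimates: when $d\geq3$ and the inequality in \eqref{eq:BS} is reversed, Biskup, Chen, Kumagai and Wang \cite{BCKW} constructed environments whose corrector is not uniformly sublinear. Recent quantitative results such as \cite{GQ} concern independent conductances. On the other hand, $p=q=1$ suffices to define $\Phi$ and a non-degenerate homogenized matrix. As far as we know, it has not been determined in any dimension $d\geq3$ which Liouville theorems hold under this assumption.

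In this paper we answer this question for every growth exponent $\beta\neq2$. Assuming \eqref{eq:pq} with $p=q=1$, we prove the first-order Liouville theorem in all dimensions (Theorem \ref{thm.Liouville}). We deduce it from a $C^{1,\alpha}$-estimate in which the Euclidean distance is replaced by a random function that agrees with it asymptotically in measure (Theorem \ref{thm.Taylor}). In Theorem \ref{thm.example} we show that there is no such theory of higher order. For $d\geq 3$ and any $\beta>2$, the space of harmonic functions of growth $O(|x|^\beta)$ can have infinite dimension.

Our starting point is the device by which M.~Ruf and T.~Ruf \cite{RR} homogenize integral functionals under the analogous moment conditions. They truncate a sequence so that it becomes uniformly bounded, and they observe that a rescaled stationary weight converges weakly in $L^1$ as soon as it is integrable. The product of the two then passes to the limit without any interior estimate. A cut at constant height is sufficient for one passage to the limit. In an iteration over many scales, however, the part that was cut off must be recovered, and \eqref{eq:meanvalue} is not available for this purpose. We therefore cut along the graph of a random barrier $\varrho^2$ with the properties
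\begin{equation*}
\varrho^2\gtrsim |x|^2+|\Phi|^2,\qquad L\varrho^2\leq K1_G.
\end{equation*}
Here $G$ is the set where the maximal function of $|a^{-1}|$ is not too large. If $v$ is harmonic and subquadratic in terms of $\varrho$, then $(v-\e\varrho^2)_+$ is bounded, has finite support, and is a subsolution with a source that lives on $G$. The first two properties let us homogenize as in \cite{RR}. The third replaces \eqref{eq:meanvalue}, because a Sobolev inequality with an exponent larger than $2$ holds on $G$.

Several tools are borrowed. A Sobolev inequality weighted by a maximal function was introduced for periodic media by Ba and Mathieu \cite{BM}. The barrier is built with Garsia's proof of the maximal ergodic theorem \cite{Ga}, which is closely related to the divisible sandpile \cite{LMPU}. Iterating a supremum norm that includes the tails is familiar from nonlocal equations \cite{Se}. Our counterexample uses insulated, highly conducting wires as in \cite{BCKW}, which we join into infinite trees.

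Section \ref{s.prelim} fixes the setting, Section \ref{s.results} contains the statements, and Section \ref{s.proofs} the proofs. The Sobolev inequality on $G$ is deterministic and is proved in the appendix.

\section{Preliminaries and notation}\label{s.prelim}
\subsection{General notation}
Throughout, $d\geq2$ and $|\cdot|$ is the Euclidean norm of a vector or the operator norm of a matrix. We write $x\sim y$ for nearest neighbors in $\Z^d$. The discrete gradient has the components $\nabla_iu(x)=u(x+e_i)-u(x)$ and obeys the rule
\begin{equation}\label{eq:product}
\nabla_i(uv)=u\nabla_iv+v(\cdot+e_i)\nabla_iu.
\end{equation}
For $R\geq0$ let $Q_R(x)=\{y\in\Z^d:\,|y-x|_\infty\leq R\}$ and $Q_R=Q_R(0)$. Averages over a finite set $Q$ are denoted by $\langle u\rangle_Q$. We use the Poincar\'e inequality in the form
\begin{equation}\label{eq:Poincare}
\big\langle|u-\langle u\rangle_{Q}|\big\rangle_{Q}\leq CR\,\langle|\nabla u|\rangle_{Q},\qquad Q=Q_R(x).
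\end{equation}
To a function $u$ on $\Z^d$ and a scale $r>0$ we associate the step function $u^{[r]}(y)=u(\lfloor ry\rfloor)$ on $\R^d$. The value of the constant $C$ may differ from line to line.

\subsection{Stationarity and ergodicity}
Let $\{\tau_z\}_{z\in\Z^d}$ be an ergodic, measure-preserving group action on a probability space $(\Omega,\mathcal F,\P)$. A measurable function $f$ on $\Omega\times\Z^d$ is stationary if $f(\tau_z\w,x)=f(\w,x+z)$, and a random subset of $\Z^d$ is stationary if its indicator is. We usually omit $\w$ and write $\E[f]$ for $\E[f(\cdot,0)]$. The ergodic theorem states that if $f$ is stationary and either integrable or nonnegative, then almost surely
\begin{equation}\label{eq:ergodic}
\lim_{r\to+\infty}\int_Pf^{[r]}\dy=|P|\,\E[f]\qquad\text{for all bounded open boxes }P\subset\R^d.
\end{equation}

\subsection{Framework and assumptions}
We collect the conductances in the diagonal matrix $a(x)={\rm diag}(a_{x,x+e_1},\dots,a_{x,x+e_d})$.
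\begin{assumption}\label{a.1}
The field $a$ is stationary, its diagonal entries belong to $(0,+\infty)$, and
\begin{equation*}
\E[|a|]+\E[|a^{-1}|]<+\infty.
\end{equation*}
\end{assumption}
Let $L$ be given by \eqref{eq:L}. We call $u$ harmonic if $Lu=0$ on $\Z^d$. We call it harmonic in $Q_R$ if it is defined on $Q_{R+1}$ and $Lu=0$ on $Q_R$. Set
\begin{equation*}
\Gamma(u)(x)=\sum_{y\sim x}a_{xy}|u(y)-u(x)|^2,\qquad\En(u)=\sum_{\Z^d}\nabla u\cdot a\nabla u,
\end{equation*}
so that $L(u^2)=2uLu+\Gamma(u)$. Summation by parts gives
\begin{equation}\label{eq:parts}
\sum_{\Z^d}vLu=-\sum_{\Z^d}\nabla v\cdot a\nabla u,\qquad \E[\zeta Lu]=-\E[\nabla\zeta\cdot a\nabla u].
\end{equation}
The first identity holds if $u$ or $v$ has finite support. The second holds if $\zeta$ is bounded and stationary and $a\nabla u$ is stationary and integrable. By the Cauchy--Schwarz inequality, every vector field $F$ satisfies
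\begin{equation}\label{eq:CS}
\sum_Q\big(|F|+|aF|\big)\leq2\Big(\sum_Q|a^{-1}|+|a|\Big)^{\frac12}\Big(\sum_QF\cdot aF\Big)^{\frac12},
\end{equation}
and the same is true with expectations in place of sums.

Let $\Hi$ be the Hilbert space of stationary vector fields with $\|F\|_{\Hi}^2=\E[F\cdot aF]<+\infty$. Let $\Hp$ be the closure in $\Hi$ of the gradients of bounded stationary functions. Since $\Hi$ embeds into $L^1$ by \eqref{eq:CS}, each element of $\Hp$ has mean zero and is the gradient of a unique function $w$ with $w(0)=0$. The corrector $\chi=(\chi_1,\dots,\chi_d)$ is defined by $\chi(0)=0$ and by the requirement that $\nabla\chi_i$ be the orthogonal projection of $-e_i$ onto $\Hp$. By \eqref{eq:parts}, the functions $\Phi_i(x)=x_i+\chi_i(x)$ are almost surely harmonic. The homogenized matrix is given by
\begin{equation*}
a_{\rm hom}e_i=\E[a\nabla\Phi_i],\qquad\text{so that}\qquad e_j\cdot a_{\rm hom}e_i=\E[\nabla\Phi_j\cdot a\nabla\Phi_i].
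\end{equation*}
It is symmetric. It is also positive definite, because $|\xi|^2=|\E[\nabla(\xi\cdot\Phi)]|^2\leq\E[|a^{-1}|]\,\xi\cdot a_{\rm hom}\xi$.

\section{Main results}\label{s.results}
We begin with the Liouville theorem. The harmonic coordinates need not be uniformly close to the Euclidean ones, so we include them in the growth condition.
\begin{theorem}\label{thm.Liouville}
Under Assumption \ref{a.1}, the following holds almost surely. If $u$ is harmonic and
\begin{equation}\label{eq:growth}
\sup_{x\in\Z^d}\frac{|u(x)|}{(1+|x|+|\Phi(x)|)^\beta}<+\infty
\end{equation}
for some $\beta\in[1,2)$, then $u=c+\xi\cdot\Phi$ for some $c\in\R$ and $\xi\in\R^d$. The harmonic functions satisfying \eqref{eq:growth} form a space of dimension $d+1$.
\end{theorem}
In particular, the harmonic functions of growth $O(|x|^\beta)$ with $\beta<2$ form a space of dimension at most $d+1$. The next theorem is the local estimate behind this result.
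\begin{theorem}\label{thm.Taylor}
Under Assumption \ref{a.1}, for almost every $\w$ there is a function $\varrho:\Z^d\to[1,+\infty)$ with
\begin{equation}\label{eq:rho}
\varrho(x)\geq\max\{|x|/4,\,|\Phi(x)|\},\qquad \tfrac1r\varrho^{[r]}(y)\to|y|\ \text{ locally in measure as }r\to+\infty,
\end{equation}
and with the following property. For every $\beta\in(1,2)$ there is $C=C(\w,\beta)$ such that, whenever $R\geq1$ and $u$ is harmonic in $Q_R$ with $|u|\leq(1+\varrho/R)^\beta$ on $Q_{R+1}$, there exists $\xi\in\R^d$ with $|\xi|\leq C/R$ and
\begin{equation*}
|u(x)-u(0)-\xi\cdot\Phi(x)|\leq C\Big(\frac{\varrho(x)}{R}\Big)^\beta\qquad\text{for all }x\in Q_{R+1}.
\end{equation*}
\end{theorem}
\begin{remark}
The hypothesis on the size of $u$ is satisfied if $|u|\leq1$. Taking $x=e_i$, we obtain for instance the gradient bound $|\nabla u(0)|\leq C(\w)R^{-1}\max_{Q_{R+1}}|u|$ for all functions that are harmonic in $Q_R$.
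\end{remark}
Our last result shows what can happen beyond quadratic growth.
\begin{theorem}\label{thm.example}
Let $d\geq3$ and $\beta>2$. There are conductances satisfying Assumption \ref{a.1} for which, almost surely, there exist linearly independent harmonic functions $u_1,u_2,\dots$ with
\begin{equation*}
\sup_{x\in\Z^d}\frac{|u_m(x)|}{(1+|x|)^\beta}<+\infty\qquad\text{and}\qquad\lim_{R\to+\infty}\frac1R\langle|u_m|\rangle_{Q_R}=0\qquad\text{for all }m\in\N.
\end{equation*}
\end{theorem}
\begin{remark}[On the optimality of the results]
a) The functions $u_m$ are sublinear in the mean. Hence the pointwise condition \eqref{eq:growth} cannot be replaced by a condition on $\langle|u|\rangle_{Q_R}$, not even for the statement that sublinear harmonic functions are constant.

b) We do not decide whether the dimension is always finite at the exponent $\beta=2$. Our proofs use the maximum principle, so unlike \cite{BFO} they do not cover systems.
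\end{remark}

\section{Proofs}\label{s.proofs}
Assumption \ref{a.1} is in force until the end of Section \ref{s.iteration}. We apply \eqref{eq:ergodic} to countably many functions, none of which depends on $u$ or $\beta$, and we discard the corresponding null sets without further comment.

\subsection{Consequences of the ergodic theorem}
The first lemma contains the lattice version of \cite[Lemma 4.1]{RR} in the form in which we use it.
\begin{lemma}\label{l.weak}
Let $f$ be stationary and real-valued. Almost surely, $f^{[r]}/r\to0$ locally in measure as $r\to+\infty$. If $f$ is integrable, then almost surely
\begin{equation*}
\lim_{n\to+\infty}\int_{\R^d}f^{[r_n]}w_n\dy=\E[f]\int_{\R^d}w\dy
\end{equation*}
whenever $r_n\to+\infty$ and the functions $w_n$ are uniformly bounded, are supported in a fixed bounded set, and converge to $w$ in measure.
\end{lemma}
\begin{proof}
For the first claim apply \eqref{eq:ergodic} to the indicators of $\{|f|>k\}$, $k\in\N$. For the second, apply it to $(|f|-k)_+$. Since $\E[(|f|-k)_+]\to0$ as $k\to+\infty$, the sequence $f^{[r_n]}$ is equi-integrable on bounded sets. By \eqref{eq:ergodic} it therefore converges to $\E[f]$ weakly in $L^1_{\rm loc}$. Equi-integrability also gives $\int|f^{[r_n]}||w_n-w|\dy\to0$.
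\end{proof}
\begin{lemma}\label{l.sublinear}
If $\nabla w\in\Hp$, then almost surely $\langle|w|\rangle_{Q_R}=o(R)$ as $R\to+\infty$.
\end{lemma}
\begin{proof}
Let $\varphi$ be bounded and stationary. Applying \eqref{eq:Poincare} to $w-\varphi$, we find that
\begin{equation*}
\limsup_{R\to+\infty}\frac1R\big\langle|w-\langle w\rangle_{Q_R}|\big\rangle_{Q_R}\leq C\,\E[|\nabla w-\nabla\varphi|].
\end{equation*}
The right-hand side tends to zero along a suitable sequence of functions $\varphi$, so the left-hand side vanishes. In particular $\langle w\rangle_{Q_R}-\langle w\rangle_{Q_{R/2}}=o(R)$. Summing over the scales $R,R/2,R/4,\dots$ gives $\langle w\rangle_{Q_R}=o(R)$, and the claim follows.
\end{proof}

\subsection{A maximum principle for sources on the good set}
By \eqref{eq:ergodic} we can fix a number $K_0$ such that the stationary set
\begin{equation}\label{eq:G}
G=\Big\{x\in\Z^d:\ \langle|a^{-1}|\rangle_{Q_r(x)}\leq K_0\text{ for all }r\geq0\Big\}
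\end{equation}
satisfies $\P(0\in G)>0$. The next lemma follows Stampacchia's method \cite{St}. Note that its conclusion holds at every site, not only on $G$.
\begin{lemma}\label{l.max}
Let $R\geq1$ and $\kappa>0$. Let $w\geq0$ be supported in $Q_R$ and satisfy $Lw\geq-\kappa1_G$. Then, with $C=C(d,K_0)$,
\begin{equation*}
\max w\leq C\kappa R\,\big(\#\{w>0\}\big)^{1/d}.
\end{equation*}
\end{lemma}
\begin{proof}
For $t\geq0$ set $w_t=(w-t)_+$, $m(t)=\#(G\cap\{w>t\})$ and $Y(t)=\sum_Gw_t$. By \eqref{eq:parts},
\begin{equation}\label{eq:level}
\En(w_t)\leq\sum\nabla w_t\cdot a\nabla w=-\sum w_tLw\leq\kappa Y(t).
\end{equation}
H\"older's inequality and Lemma \ref{l.Sobolev}, with the exponent $\frac{2d}{d-1}$, give $Y\leq Cm^{\frac{d+1}{2d}}(R\kappa Y)^{\frac12}$. Hence
\begin{equation*}
Y(t)\leq C\kappa R\,m(t)^{\frac{d+1}{d}}.
\end{equation*}
The function $Y$ is piecewise affine with $Y'=-m$. As long as $Y>0$, we therefore have $(Y^{\frac1{d+1}})'\leq-C^{-1}(\kappa R)^{-\frac d{d+1}}$. It follows that $Y(t_0)=0$ for some
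\begin{equation*}
t_0\leq C(\kappa R)^{\frac d{d+1}}Y(0)^{\frac1{d+1}}\leq C\kappa R\,m(0)^{\frac1d}.
\end{equation*}
Now \eqref{eq:level} shows that $w_{t_0}$ is constant. Since its support is finite, it vanishes.
\end{proof}

\subsection{Construction of the barrier}
The function $|\Phi|^2$ is a natural candidate for the barrier, but it has two defects: $L|\Phi|^2$ is merely integrable, and $|\Phi|$ need not dominate $|x|$. We repair each of them by adding a stationary function. The first lemma is Garsia's argument \cite{Ga}.
\begin{lemma}\label{l.filling}
Let $f$ be stationary and integrable with $\E[f]<0$. Then there is a stationary function $\psi$ with values in $[0,+\infty)$ such that almost surely $L\psi\leq-f$.
\end{lemma}
\begin{proof}
Set $\mu(x)=\sum_{y\sim x}a_{xy}$ and $Pv(x)=\mu(x)^{-1}\sum_{y\sim x}a_{xy}v(y)$. For stationary $v\geq0$ we have $\E[\mu Pv]=\E[\mu v]$. Define
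\begin{equation*}
\psi_0=0,\qquad\psi_{n+1}=(P\psi_n+f/\mu)_+.
\end{equation*}
By induction, these stationary functions increase with $n$ and satisfy $\E[\mu\psi_n]<+\infty$. Taking expectations in $\mu\psi_{n+1}\leq\mu P\psi_n+f1_{\{\psi_{n+1}>0\}}$ gives $\E[f1_{\{\psi_{n+1}>0\}}]\geq0$. The limit $\psi=\sup_n\psi_n$ thus satisfies
\begin{equation*}
\E[f1_{\{\psi>0\}}]\geq0,\qquad\psi\geq P\psi+f/\mu.
\end{equation*}
Since $\E[f]<0$, the first inequality implies $\P(\psi(0)=0)>0$. By ergodicity, $\psi$ almost surely vanishes at some site. By the second inequality, finiteness of $\psi$ passes from a site to its neighbors. So $\psi$ is finite everywhere, and $L\psi=\mu(P\psi-\psi)\leq-f$.
\end{proof}
\begin{lemma}\label{l.dominate}
There is a stationary function $g$ with values in $[0,+\infty)$ and $\E[\Gamma(g)]<+\infty$ such that almost surely $L(g^2)\leq\Gamma(g)$ and, for some finite $C_0=C_0(\w)\geq0$,
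\begin{equation}\label{eq:dominate}
|\chi(x)|\leq\tfrac12|x|+g(x)+C_0\qquad\text{for all }x\in\Z^d.
\end{equation}
\end{lemma}
\begin{proof}
\textbf{Step 1:} We find a stationary function $g_0$ satisfying \eqref{eq:dominate}. Let $\eta=(2+2^{d+2})^{-1}$ and
\begin{equation*}
S=\Big\{z\in\Z^d:\ \sum_{Q_r(z)}|\chi-\chi(z)|\leq\eta r^{d+1}\text{ for all }r\geq n\Big\}.
\end{equation*}
This set is stationary because $\nabla\chi$ is. By Lemma \ref{l.sublinear} we can fix $n\in\N$ such that $\P(0\in S)>0$, and then $S\neq\emptyset$ almost surely. For $z,z'\in S$ and $r=n+|z-z'|$ we have $Q_r(z)\subset Q_{2r}(z')$ and $\#Q_r\geq r^d$. Averaging the triangle inequality over $Q_r(z)$ gives
\begin{equation*}
|\chi(z)-\chi(z')|\leq\eta(1+2^{d+1})r=\tfrac12(n+|z-z'|).
\end{equation*}
Consequently the stationary function
\begin{equation*}
g_0(x)=\sup_{z\in S}\Big(|\chi(x)-\chi(z)|-\tfrac12(n+|x-z|)\Big)_+
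\end{equation*}
vanishes on $S$. Moreover $g_0(x)\leq g_0(y)+|\chi(x)-\chi(y)|+\frac12|x-y|$, so $g_0$ is finite and $\nabla g_0\in\Hi$. Inserting any fixed $z\in S$ in the supremum gives \eqref{eq:dominate} for $g_0$.

\smallskip
\textbf{Step 2:} Consider the real-valued stationary functions $g\geq g_0$ that vanish on $S$ and satisfy $\nabla g\in\Hi$. Their gradients form a non-empty convex subset of $\Hi$. This subset is closed. Indeed, if $\nabla g_k$ converges in $\Hi$, then a subsequence converges almost surely on every edge, and since all $g_k$ vanish on $S\neq\emptyset$, the functions themselves converge pointwise along it. Let $g$ be the element for which $\|\nabla g\|_\Hi$ is minimal.

If $\zeta\geq0$ is bounded, stationary and zero on $S$, then $g+t\zeta$ is a competitor for all $t>0$. By \eqref{eq:parts} this implies $\E[\zeta Lg]\leq0$. Hence $Lg\leq0$ outside $S$, while $g=0$ on $S$. It follows that $L(g^2)=2gLg+\Gamma(g)\leq\Gamma(g)$. Finally, \eqref{eq:dominate} holds since $g\geq g_0$.
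\end{proof}
\begin{proposition}\label{p.barrier}
There is a deterministic constant $K$ such that, almost surely, some function $\varrho:\Z^d\to[1,+\infty)$ satisfies \eqref{eq:rho} and
\begin{equation}\label{eq:barrier}
L(\varrho^2)\leq K1_G.
\end{equation}
\end{proposition}
\begin{proof}
The function $L|\Phi|^2=\Gamma(\Phi)$ is stationary and integrable. Since $\P(0\in G)>0$, we can choose $K$ so large that $f=\Gamma(\Phi)+\Gamma(g)-K1_G$ has negative mean. With $\psi$ from Lemma \ref{l.filling} and $g,C_0$ from Lemma \ref{l.dominate}, define
\begin{equation*}
\varrho^2=1+C_0^2+|\Phi|^2+g^2+\psi.
\end{equation*}
Then $L(\varrho^2)\leq\Gamma(\Phi)+\Gamma(g)-f=K1_G$. From $|x|\leq|\Phi|+|\chi|$ and \eqref{eq:dominate} we obtain $|x|\leq2(|\Phi|+g+C_0)\leq4\varrho$. The convergence in \eqref{eq:rho} follows from Lemma \ref{l.sublinear} applied to $\chi$ and Lemma \ref{l.weak} applied to $(g^2+\psi)^{1/2}$.
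\end{proof}

\subsection{Compactness for truncated sequences}
From now on $\w$ is fixed, and constants may depend on it. We first homogenize bounded subsolutions by the method of oscillating test functions. The uniform bound is what allows us to use Lemma \ref{l.weak}.
\begin{lemma}\label{l.hom}
Let $M,\kappa>0$ and $r_n\to+\infty$. Let $w_n:\Z^d\to[0,M]$ be supported in $Q_{Mr_n}$ with $Lw_n\geq-\kappa r_n^{-2}$. Then a subsequence of $w_n^{[r_n]}$ converges in $L^1(\R^d)$, and its limit $\bar w$ satisfies $\dv(a_{\rm hom}\nabla\bar w)\geq-\kappa$ in the sense of distributions.
\end{lemma}
\begin{proof}
We drop the index $n$. The function $Lw$ is supported in $Q_{Mr+1}$ and has sum zero, so $\sum|Lw|=2\sum(Lw)_-$. Using also $\En(w)=-\sum wLw$, \eqref{eq:CS} and \eqref{eq:ergodic}, we obtain
\begin{equation}\label{eq:apriori}
\sum|Lw|+\En(w)\leq Cr^{d-2},\qquad\sum\big(|\nabla w|+|a\nabla w|\big)\leq Cr^{d-1}.
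\end{equation}
Thus $w^{[r]}$ is bounded in $BV(\R^d)$ with uniformly bounded support, and a subsequence converges in $L^1$ to some $\bar w$. For $\eta\in C_c^\infty(\R^d)$ write $\eta_r(x)=\eta(x/r)$. We claim that
\begin{equation}\label{eq:flux}
r^{1-d}\sum\eta_r\,\nabla w\cdot ae_i\to-\int\bar w\,\nabla\eta\cdot a_{\rm hom}e_i\dy.
\end{equation}
To prove this we write $e_i=\nabla\Phi_i-\nabla\chi_i$. Testing $L\Phi_i=0$ with $\eta_rw$ and using \eqref{eq:product} gives
\begin{equation*}
r^{1-d}\sum\eta_r\,\nabla w\cdot a\nabla\Phi_i=-r^{-d}\sum_{j=1}^d\sum w(\cdot+e_j)\,(r\nabla_j\e^{0}\eta_r)\,(a\nabla\Phi_i)_j.
\end{equation*}
The field $a\nabla\Phi_i$ is stationary and integrable. After rescaling, the other two factors are uniformly bounded and converge in measure to $\bar w$ and $\partial_j\eta$. By Lemma \ref{l.weak}, this expression converges to the right-hand side of \eqref{eq:flux}.

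It remains to show that the term with $\nabla\chi_i$ vanishes in the limit. If $\varphi$ is bounded and stationary, then \eqref{eq:product} and \eqref{eq:apriori} yield
\begin{equation*}
\Big|\sum\eta_r\nabla w\cdot a\nabla\varphi\Big|\leq\sum|\eta_r\varphi Lw|+\frac Cr\|\varphi\|_\infty\sum|a\nabla w|\leq C\|\varphi\|_\infty r^{d-2}.
\end{equation*}
We estimate the remainder $\nabla\chi_i-\nabla\varphi$ by the Cauchy--Schwarz inequality, \eqref{eq:apriori} and \eqref{eq:ergodic}, and arrive at
\begin{equation*}
\limsup_{n\to+\infty}r^{1-d}\Big|\sum\eta_r\nabla w\cdot a\nabla\chi_i\Big|\leq C\|\nabla\chi_i-\nabla\varphi\|_\Hi
\end{equation*}
with $C$ independent of $\varphi$. Letting $\varphi$ run through a fixed sequence with $\nabla\varphi\to\nabla\chi_i$ in $\Hi$ proves \eqref{eq:flux}.

Finally, let $0\leq\zeta\in C_c^\infty(\R^d)$. Then
\begin{equation*}
-\kappa r^{-d}\sum\zeta_r\leq r^{2-d}\sum\zeta_rLw=-r^{1-d}\sum_{i=1}^d\sum(r\nabla_i\zeta_r)\,\nabla w\cdot ae_i.
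\end{equation*}
Since $r\nabla_i\zeta_r=(\partial_i\zeta)_r+O(1/r)$, \eqref{eq:apriori} and \eqref{eq:flux} give $-\kappa\int\zeta\dy\leq\int\bar w\,\dv(a_{\rm hom}\nabla\zeta)\dy$.
\end{proof}
We now truncate along the barrier. This is done twice, first to identify the limit of a sequence of harmonic functions and then to improve the mode of convergence.
\begin{proposition}\label{p.compact}
Let $\gamma\in(1,2)$, $r_n\to+\infty$ and $R_n/r_n\to+\infty$. Let $v_n$ be harmonic in $Q_{R_n}$ with $|v_n|\leq(1+\varrho/r_n)^\gamma$ on $Q_{R_n+1}$. Then there are $c\in\R$ and $\xi\in\R^d$ with $|c|\leq1$ and $|\xi|\leq4$ such that, along a subsequence,
\begin{equation*}
\max_{Q_{R_n+1}}\frac{|v_n-c-\xi\cdot\Phi/r_n|}{(1+\varrho/r_n)^2}\to0.
\end{equation*}
\end{proposition}
\begin{proof}
Write $s_n=\varrho/r_n$. We start with an observation. Suppose that $v$ is harmonic in $Q_{R_n}$ with $|v|\leq6(1+s_n)^\gamma$. For $\e>0$ and $b\in\R$ put
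\begin{equation}\label{eq:trunc}
w=(v-\e s_n^2+b)_+\ \text{ on }Q_{R_n+1},\qquad w=0\ \text{ elsewhere}.
\end{equation}
Since $\gamma<2$, the function $s_n$ is bounded on $\{w>0\}$ by a constant depending only on $\e,b,\gamma$. By \eqref{eq:rho} there is thus $M=M(\e,b,\gamma)$ such that $0\leq w\leq M$ and $\{w>0\}\subset Q_{Mr_n}$. For large $n$ this cube lies in $Q_{R_n}$. At a site with $w>0$ we then have $Lw\geq L(v-\e s_n^2)$, and at a site with $w=0$ we have $Lw\geq0$. Hence \eqref{eq:barrier} implies
\begin{equation}\label{eq:sub}
Lw\geq-\e Kr_n^{-2}1_G\qquad\text{on }\Z^d.
\end{equation}

\textbf{Step 1:} Identification of the limit. For $k\in\N$ let $w^\pm_{k,n}$ be given by \eqref{eq:trunc} with $v=\pm v_n$, $\e=1/k$ and $b=k$. By Lemma \ref{l.hom} and a diagonal argument, along a subsequence $(w_{k,n}^\pm)^{[r_n]}\to\bar w_k^\pm$ in $L^1$ for every $k$, where
\begin{equation*}
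\dv(a_{\rm hom}\nabla\bar w_k^\pm)\geq-K/k.
\end{equation*}
Fix a ball $B=\{|y|<T\}\subset\R^d$ and let $k>2(2+T)^2$. At sites where $s_n\leq T+1$ we have $w^\pm_{k,n}=\pm v_n-s_n^2/k+k$. By \eqref{eq:rho}, the part of $B$ where $s_n^{[r_n]}>T+1$ has measure tending to zero. Therefore $v_n^{[r_n]}$ converges locally in measure to a function $\bar v$ with $|\bar v(y)|\leq(1+|y|)^\gamma$, and
\begin{equation*}
\bar w_k^\pm=\pm\bar v-|y|^2/k+k\qquad\text{on }B.
\end{equation*}
Letting $k\to+\infty$ and then $T\to+\infty$, we find that $\dv(a_{\rm hom}\nabla\bar v)=0$ on $\R^d$. The classical Liouville theorem gives $\bar v(y)=c+\xi\cdot y$, and the bound on $\bar v$ implies $|c|\leq1$ and $|\xi|\leq4$.

\smallskip
\textbf{Step 2:} Uniform convergence. The function $\tilde v_n=v_n-c-\xi\cdot\Phi/r_n$ is harmonic in $Q_{R_n}$ and satisfies $|\tilde v_n|\leq6(1+s_n)^\gamma$. By Step 1 and Lemma \ref{l.sublinear}, $\tilde v_n^{[r_n]}\to0$ locally in measure. Fix $\e>0$ and define $w_n$ by \eqref{eq:trunc} with $v=\pm\tilde v_n$ and $b=-\e$. Then $\{w_n>0\}\subset Q_{Mr_n}\cap\{|\tilde v_n|>\e\}$, so $\#\{w_n>0\}=o(r_n^d)$. By \eqref{eq:sub} and Lemma \ref{l.max},
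\begin{equation*}
\max w_n\leq C\e Kr_n^{-2}\cdot Mr_n\cdot o(r_n)\to0.
\end{equation*}
Thus $|\tilde v_n|\leq\e(s_n^2+2)$ on $Q_{R_n+1}$ for large $n$. As $\e$ was arbitrary, the proof is complete.
\end{proof}

\subsection{Proof of the Taylor estimate and of the Liouville theorem}\label{s.iteration}
The previous proposition allows us to descend by one scale.
\begin{lemma}\label{l.step}
For $\gamma\in(1,2)$ and $\theta\in(0,1)$ there is $r_*=r_*(\w,\gamma,\theta)\geq1$ with the following property. Let $r\geq r_*$ and $R\geq r_*r$, and let $v$ be harmonic in $Q_R$ with $|v|\leq(r+\varrho)^\gamma$ on $Q_{R+1}$. Then there are $c$ and $\xi$ with $|c|\leq r^\gamma$, $|\xi|\leq4r^{\gamma-1}$ and
\begin{equation*}
|v-c-\xi\cdot\Phi|\leq2(\theta r+\varrho)^\gamma\qquad\text{on }Q_{R+1}.
\end{equation*}
\end{lemma}
\begin{proof}
Otherwise there are counterexamples $v_n$ with $r_n\geq n$ and $R_n\geq nr_n$. Apply Proposition \ref{p.compact} to $r_n^{-\gamma}v_n$, and set $\tilde v_n=r_n^{-\gamma}v_n-c-\xi\cdot\Phi/r_n$ and $s_n=\varrho/r_n$. Since $\gamma>1$, there is $M$ such that
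\begin{equation*}
|\tilde v_n|\leq(1+s_n)^\gamma+1+4s_n\leq2s_n^\gamma\qquad\text{wherever }s_n\geq M.
\end{equation*}
Where $s_n\leq M$, Proposition \ref{p.compact} gives $|\tilde v_n|\leq2\theta^\gamma$ for large $n$ in the subsequence. So the pair $(r_n^\gamma c,r_n^{\gamma-1}\xi)$ has the required properties for $v_n$, a contradiction.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm.Taylor}]
Let $\varrho$ be given by Proposition \ref{p.barrier}. Fix $\gamma\in(\beta,2)$ and $\theta\in(0,1)$ with $\theta^{\beta-\gamma}\geq2$, and let $r_*$ be as in Lemma \ref{l.step}. After multiplying $u$ by $R^\beta$ we have $|u|\leq(R+\varrho)^\beta$, and we must find $\xi$ with
\begin{equation}\label{eq:goal}
|\xi|\leq CR^{\beta-1},\qquad|u-u(0)-\xi\cdot\Phi|\leq C\varrho^\beta.
\end{equation}
If $R<r_*^2$, then $\xi=0$ works because $\varrho\geq1$. Otherwise set $t_k=\theta^kR/r_*$ and $A=r_*^\beta$, and let $n$ be the first index with $t_n<r_*$. We construct functions $\ell_0=0$ and $\ell_{k+1}=\ell_k+c_k+\xi_k\cdot\Phi$ such that
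\begin{equation}\label{eq:induction}
|u-\ell_k|\leq At_k^{\beta-\gamma}(t_k+\varrho)^\gamma\quad(k\leq n),\qquad|c_k|\leq At_k^\beta,\quad|\xi_k|\leq4At_k^{\beta-1}\quad(k<n).
\end{equation}
For $k=0$ the first bound follows from $|u|\leq A(t_0+\varrho)^\beta$. Given $\ell_k$ with $k<n$, apply Lemma \ref{l.step} with $r=t_k$ to $A^{-1}t_k^{\gamma-\beta}(u-\ell_k)$. This yields $c_k$ and $\xi_k$, and it yields the bound for $k+1$ because $2t_k^{\beta-\gamma}\leq t_{k+1}^{\beta-\gamma}$.

Write $\ell_n=c+\xi\cdot\Phi$. Summing a geometric series gives $|\xi|\leq CR^{\beta-1}$. Given $x\in Q_{R+1}$, let $k\leq n$ be the first index with $t_k\leq\varrho(x)$, or $k=n$ if there is none. If $k=0$, then $|u(x)|\leq A(2\varrho(x))^\beta$. If $k>0$, then $t_k$ and $\varrho(x)$ are comparable with constants depending only on $\theta$ and $r_*$. In both cases $|u(x)-\ell_k(x)|\leq C\varrho(x)^\beta$. Moreover, since $|\Phi|\leq\varrho$,
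\begin{equation*}
|\ell_n(x)-\ell_k(x)|\leq\sum_{k\leq j<n}\big(At_j^\beta+4At_j^{\beta-1}\varrho(x)\big)\leq C\varrho(x)^\beta.
\end{equation*}
Hence $|u-\ell_n|\leq C\varrho^\beta$. At $x=0$ this gives $|u(0)-c|\leq C$, and \eqref{eq:goal} follows.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm.Liouville}]
By \eqref{eq:growth} and \eqref{eq:rho} we have $|u|\leq C\varrho^\beta\leq CR^\beta(1+\varrho/R)^{\beta'}$ for any fixed $\beta'\in(\beta,2)$ and all $R\geq1$. Theorem \ref{thm.Taylor} with the exponent $\beta'$ provides vectors $\xi_R$ such that
\begin{equation*}
|u(x)-u(0)-\xi_R\cdot\Phi(x)|\leq CR^{\beta-\beta'}\varrho(x)^{\beta'}\qquad\text{for }x\in Q_R.
\end{equation*}
Letting $R\to+\infty$, we see that $u$ is a pointwise limit of elements of the finite-dimensional space spanned by $1,\Phi_1,\dots,\Phi_d$. It therefore belongs to this space. These $d+1$ functions satisfy \eqref{eq:growth}, and they are linearly independent by Lemma \ref{l.sublinear}.
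\end{proof}

\subsection{Optimality of the growth exponent}
We place infinitely many disjoint, insulated forests in $\Z^3$. Each of them carries a current that comes from infinity and leaks into the surrounding medium. The forests come in pairs with opposite currents, so that the leakage can be corrected at finite energy per unit volume.
\begin{proof}[Proof of Theorem \ref{thm.example}]
It suffices to consider $d=3$. For $d>3$ we extend conductances and harmonic functions so that they do not depend on $x_4,\dots,x_d$, and give conductance $1$ to the edges in the new directions. Fix $\delta\in(0,1/4)$ such that $(2+\delta)/(1-\delta)\leq\beta$. Let $\Omega=\mathbf Z_2^3$, where $\mathbf Z_2$ denotes the $2$-adic integers, with the Haar measure and the action $\tau_z\w=\w+z$. This action is ergodic since $\Z^3$ is dense in $\Omega$. We write $\nu$ for the $2$-adic valuation.

\smallskip
\textbf{Step 1:} The forests. For $k\geq0$ set
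\begin{equation*}
n_{3k}=(k,k,k),\qquad n_{3k+1}=(k+1,k,k),\qquad n_{3k+2}=(k+1,k+1,k).
\end{equation*}
Call $p\in\mathbf Z_2^3$ a node of generation $j$ if $(\nu(p_1),\nu(p_2),\nu(p_3))=n_j$. Write $j=3k+i-1$ with $i\in\{1,2,3\}$. For a node $p$ of generation $j$, exactly one of the points $p\pm2^ke_i$ is a node of generation $j+1$, and every node of generation $j+1$ arises in this way from exactly two nodes. The arm of $p$ is the straight lattice path from $p$ to this node. Its vertices are the $2^k$ points of the path other than the last one, and we say that they have level $k$.

Different arms have no vertex in common. Indeed, at a vertex other than $p$, the $i$th valuation is smaller than $k$ and the other two are those of $n_j$. So the three valuations of a vertex determine $j$, and arms of the same generation are clearly disjoint. The arms of level at least $l$ therefore form a forest $T^l$. Every vertex has a parent, namely the next point on its arm, and the leaves are the nodes of generation $3l$. The descendants of a vertex include the vertex itself.

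With $\mathbf 1=(1,1,1)$ and $m\geq1$ define the stationary forests
\begin{equation*}
T_m^\pm=\{x\in\Z^3:\ \w+x\mp2^m\mathbf 1\in T^{m+2}\}.
\end{equation*}
Then $T_m^-=T_m^+-z_m$ with $z_m=2^{m+1}\mathbf1$. For $x\in T_m^\pm$, at least two coordinates of $\w+x$ are congruent to $\pm2^m$ modulo $2^{m+2}$. These residue classes are pairwise disjoint, and hence so are the forests. Let $U$ be the complement of their union. We record four facts.
\begin{itemize}
\item[(a)] Every edge whose endpoints both lie outside $U$ is an edge of a forest.
\item[(b)] Any $x,y\in U$ are joined by a path in $U$ of length at most $C|x-y|$.
\item[(c)] For $k\geq m+2$, the probability that $0$ is a vertex of level $k$ in $T_m^\pm$ lies between $C^{-1}4^{-k}$ and $C4^{-k}$. At most $2k$ forests have vertices of level $k$.
\item[(d)] If $x\in T_m^\pm$ has level $k$, then at least two coordinates of $\w+x\mp2^m\mathbf1$ are divisible by $2^k$.
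\end{itemize}
Here (c) and (d) are immediate from the construction. For the other two, call the $i$th coordinate of $x$ odd if $\w_i+x_i$ is odd. A forest vertex has at most one odd coordinate. If the $i$th one is odd, then the vertex lies in the interior of an arm parallel to $e_i$, and both edges at it in this direction are forest edges. Every edge parallel to $e_i$ has an endpoint whose $i$th coordinate is odd, which proves (a). The sites with at least two odd coordinates lie in $U$ and form a subdivided cubic lattice. A site of $U$ with exactly one odd coordinate is adjacent to this lattice. If $x\in U$ has no odd coordinate, then $x+e_1\in U$ by what we have just seen, and $x+e_1$ has one odd coordinate. This proves (b).

\smallskip
\textbf{Step 2:} The conductances. For a forest vertex $x$, let $k(x)$ be its level and $t(x)$ its graph distance from the leaves below it. By (a), the number $\deg_U(x)$ of its neighbors in $U$ lies between $3$ and $5$. Define a potential $h$ on the forests by
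\begin{equation*}
h=1\ \text{ at the leaves},\qquad h(\text{parent of }x)=h(x)+2^{(1+\delta)k(x)}.
\end{equation*}
This is consistent, because all paths from a vertex down to a leaf run through the same sequence of levels. Further set
\begin{equation*}
\lambda(x)=2^{2\delta k(x)},\qquad I(x)=\sum_{y\text{ descendant of }x}\deg_U(y)\lambda(y).
\end{equation*}
A vertex of level $k$ has at most $C8^{k-l}2^l$ descendants of level $l$. With $k=k(x)$ it follows that
\begin{equation}\label{eq:sizes}
t(x)\leq C2^k,\qquad1\leq h(x)\leq C2^{(2+\delta)k},\qquad1+t(x)\leq I(x)\leq C8^k.
\end{equation}
We give conductance $I(x)2^{-(1+\delta)k(x)}$ to the edge from $x$ to its parent, conductance $\lambda(x)/h(x)$ to each edge from $x$ to $U$, and conductance $1$ to all edges within $U$. By \eqref{eq:sizes}, the first two values and their inverses are at most $C2^{(2-\delta)k}$. So (c) gives
\begin{equation*}
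\E[|a|]+\E[|a^{-1}|]\leq C+C\sum_{k}k\,4^{-k}2^{(2-\delta)k}<+\infty,
\end{equation*}
and Assumption \ref{a.1} holds.

\smallskip
\textbf{Step 3:} The harmonic functions. Let $h_m^\pm$ be equal to $h$ on $T_m^\pm$ and to zero elsewhere, and let $f_m^\pm=Lh_m^\pm$. At $x\in T_m^\pm$ we have
\begin{equation*}
f_m^\pm(x)=I(x)-\sum_{y\text{ child of }x}I(y)-\deg_U(x)\lambda(x)=0.
\end{equation*}
At $y\notin T_m^\pm$, the value $f_m^\pm(y)$ is the sum of $\lambda$ over the neighbors of $y$ in $T_m^\pm$. Hence $f_m^\pm$ is stationary and supported in $U$, and $f_m^-=f_m^+(\cdot+z_m)$. Moreover $\E[(f_m^+)^2]\leq C\sum_k4^{-k}2^{4\delta k}<+\infty$.

If $f_m^+(0)\neq0$, then both $0$ and $-z_m$ lie in $U$. By (b) they are joined by a path of length at most $C_m$ whose edges have conductance $1$. For bounded stationary $\zeta$ we deduce that
\begin{equation*}
\big|\E[(f_m^+-f_m^-)\zeta]\big|=\big|\E\big[f_m^+(0)\,(\zeta(0)-\zeta(-z_m))\big]\big|\leq C_m\|\nabla\zeta\|_\Hi.
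\end{equation*}
By the Riesz representation theorem and \eqref{eq:parts}, there is a function $w_m$ with $\nabla w_m\in\Hp$ and $-Lw_m=f_m^+-f_m^-$. Then
\begin{equation*}
u_m=h_m^+-h_m^-+w_m
\end{equation*}
is almost surely harmonic.

These functions are linearly independent. Indeed, a vertex $x\in T_m^+$ of level $k>m+2$ has $t(x)\geq2^{k-1}$. By \eqref{eq:sizes}, the energy of $h_m^+$ on the edge from $x$ to its parent is then
\begin{equation*}
I(x)2^{(1+\delta)k}\geq2^{(2+\delta)k-1}.
\end{equation*}
By (c) and \eqref{eq:ergodic}, the energy of $h_m^+$ on the edges of $T_m^+$ in $Q_R$, divided by $R^3$, tends to infinity. For each $w_l$ the corresponding quantity stays bounded. If a finite sum $\sum_lc_lu_l$ vanishes, then $c_m\nabla h_m^+=-\sum_lc_l\nabla w_l$ on the edges of $T_m^+$, which forces $c_m=0$.

\smallskip
\textbf{Step 4:} Growth. By (c) and (d), the probability that $Q_{2^{(1-\delta)k}}$ contains a vertex of level $k$ is at most $Ck4^{-\delta k}$. By the Borel--Cantelli lemma, almost surely
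\begin{equation}\label{eq:BC}
2^{k(x)}\leq CR'\quad\text{for all }R\geq1\text{ and all forest vertices }x\in Q_R,\qquad\text{where }R'=R^{\frac1{1-\delta}}.
\end{equation}
Here and below the constants may depend on $\w$ and $m$. In particular $h_m^\pm\leq C(R')^{2+\delta}$ on $Q_R$.

To bound $w_m$, fix $x_0\in U$ and join $x\in Q_R$ to $x_0$ by a path as follows. If $x$ is a forest vertex of level $k$, first descend to a leaf. By \eqref{eq:sizes}, the sum of the inverse conductances along this part is at most
\begin{equation*}
\sum_{0\leq t\leq C2^k}\frac{2^{(1+\delta)k}}{1+t}\leq C2^{(1+2\delta)k}.
\end{equation*}
Then step into $U$ along an edge of conductance $\lambda\geq1$, and continue by (b) along a self-avoiding path. By \eqref{eq:BC} the whole path stays in $Q_{CR'}$, and its inverse conductances sum to at most $C(R')^{1+2\delta}$. The Cauchy--Schwarz inequality and \eqref{eq:ergodic} give
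\begin{equation*}
|w_m(x)-w_m(x_0)|^2\leq C(R')^{1+2\delta}\sum_{Q_{CR'}}\nabla w_m\cdot a\nabla w_m\leq C(R')^{4+2\delta}.
\end{equation*}
Altogether $|u_m|\leq C(R')^{2+\delta}\leq CR^\beta$ on $Q_R$.

Finally, by (d) the forest $T_m^\pm$ has at most $CR(1+R2^{-k})^2$ vertices of level $k$ in $Q_R$. Therefore
\begin{equation*}
\langle h_m^\pm\rangle_{Q_R}\leq C\sum_{2^k\leq CR'}2^{(2+\delta)k}\big(R^{-2}+4^{-k}\big)\leq C(R')^{2+\delta}R^{-2},
\end{equation*}
which is $o(R)$ because $\delta<1/4$. Together with Lemma \ref{l.sublinear} for $w_m$, this shows that $\langle|u_m|\rangle_{Q_R}=o(R)$.
\end{proof}

\appendix
\section{A Sobolev inequality on the good set}
The following inequality is a lattice relative of the one in \cite{BM}. It holds for arbitrary positive conductances.
\begin{lemma}\label{l.Sobolev}
Let $G$ be defined by \eqref{eq:G} and let $q=\frac{2d}{d-1}$. If $R\geq1$ and $w$ is supported in $Q_R$, then
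\begin{equation*}
\|w\|_{\ell^q(G)}\leq C(d,K_0)\,\big(R\,\En(w)\big)^{1/2}.
\end{equation*}
\end{lemma}
\begin{proof}
Write $Q^k(x)=Q_{2^k-1}(x)$, so that $Q^0(x)=\{x\}$. Let $n$ be the smallest integer with $2^n-1\geq2R+1$. Since $\langle w\rangle_{Q^k(x)}\to0$ as $k\to+\infty$, telescoping and \eqref{eq:Poincare} give, for $x\in Q_R$,
\begin{equation*}
|w(x)|\leq C\sum_{k\geq1}2^k\langle|\nabla w|\rangle_{Q^k(x)}\leq C\sum_{k=1}^n2^k\langle|\nabla w|\rangle_{Q^k(x)}.
\end{equation*}
The second inequality holds because $Q^n(x)$ contains the support of $\nabla w$, so that the terms with $k\geq n$ decay like $2^{(1-d)(k-n)}$ times the $n$th term. Set $b_k(x)=\langle\nabla w\cdot a\nabla w\rangle_{Q^k(x)}$. For $x\in G$, the Cauchy--Schwarz inequality gives
\begin{equation*}
\langle|\nabla w|\rangle_{Q^k(x)}\leq K_0^{1/2}\,b_k(x)^{1/2}.
\end{equation*}
Now $\|b_k\|_{\ell^1}=\En(w)$ and $\|b_k\|_{\ell^\infty}\leq C2^{-kd}\En(w)$. Since $1-2/q=1/d$, interpolation yields $\|b_k\|_{\ell^{q/2}}\leq C2^{-k}\En(w)$. Hence
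\begin{equation*}
\|w\|_{\ell^q(G)}\leq C\sum_{k=1}^n2^k\|b_k\|_{\ell^{q/2}}^{1/2}\leq C\sum_{k=1}^n2^{k/2}\En(w)^{1/2}\leq C\big(R\,\En(w)\big)^{1/2}.\qedhere
\end{equation*}
\end{proof}

\end{document}
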